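# The Adian–Rabin theorem for groups with quadratic Dehn function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Olshanskii and Sapir constructed one group with quadratic Dehn function that cannot be recognised among groups with quadratic Dehn function. We show that no group satisfying a quadratic isoperimetric inequality can be recognised in this class, even up to quasi-isometry. Triviality is undecidable in the class, even for groups with a finite 2-dimensional classifying space, and the full Adian–Rabin theorem holds in the class. The proof does not use the Olshanskii–Sapir area estimates.

## 1. Introduction

Call a finitely presented group a *QD group* if its Dehn function is at most quadratic. A decision problem is *undecidable among QD groups* if no algorithm answers it correctly on all finite presentations of QD groups. A presentation is *aspherical* if its presentation complex is. A group with a finite aspherical presentation is torsion-free and has geometric dimension at most 2.

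### Previous results

Adian [A] and Rabin [R] proved that triviality, and every other Markov property, is undecidable among finitely presented groups. Collins and Miller [CM] proved that triviality remains undecidable in dimension 2, without a bound on the Dehn function. Bridson [Br] proved that isomorphism is undecidable among combable groups.

Groups with subquadratic Dehn function are hyperbolic. For them isomorphism is decidable, by Sela [Se] and Dahmani–Guirardel [DG].

For QD groups, the strongest previous result known to us is due to Olshanskii and Sapir [OS22, Theorem 1.1], building on [OS20]: *there exists a QD group $\bar G$ such that isomorphism with $\bar G$ is undecidable among QD groups.* Their $\bar G$ is specially constructed. The groups compared with it are HNN extensions of one fixed group over finite subgroups, and they are distinguished by centralisers of torsion elements. This does not address triviality, hyperbolicity or quasi-isometry.

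### New results

**Theorem A.** There is an algorithm that takes finite presentations of groups $Q,B,Z$ and a word $u$ in the generators of $Q$, and outputs a finite presentation $\mathcal P$ of a group $\Gamma$ with the following properties.

1. If $u=1$ in $Q$, then $\Gamma\cong Z$.
2. If $u\ne1$ in $Q$, then $\Gamma$ contains $B$ and $\mathbb Z^2$. In this case $\Gamma$ is QD if $B$ is QD, and $\mathcal P$ is aspherical if the given presentation of $B$ is aspherical.

There is no hypothesis on $Q$ or $Z$.

**Corollary B.** Triviality is undecidable among QD groups that admit a finite aspherical presentation. In particular, the word problem is not uniformly solvable for these groups.

**Corollary C.** Let $\bar G$ be *any* QD group. Each of the properties "isomorphic to $\bar G$", "commensurable with $\bar G$" and "quasi-isometric to $\bar G$" is undecidable among QD groups.

**Corollary D (Adian–Rabin for QD groups).** Let $\mathsf P$ be an isomorphism-invariant property. Suppose that some QD group $G_+$ has $\mathsf P$, and that some QD group $G_-$ embeds in no QD group with $\mathsf P$. Then $\mathsf P$ is undecidable among QD groups. This applies to being finite, abelian, amenable, free, hyperbolic, torsion-free, residually finite, linear, CAT(0) or biautomatic.

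**Corollary E.**

1. Let $\mathcal C$ be an isomorphism-closed class of groups whose finite presentations form a recursively enumerable set. If $\mathcal C$ contains every QD group, then it contains every finitely presented group.
2. No finitely generated group with solvable word problem contains every QD group.

By [DG], "quadratic" cannot be replaced by "subquadratic" in Corollary B. As in the statement of [OS22, Theorem 1.1], the input is a presentation alone, without an isoperimetric constant. For Corollary B this is necessary, since with the constant one can solve the word problem and decide triviality.

### Method and credits

We use an $S$-machine and a hub relation, in the sense of Sapir, Birget and Rips [SBR]. Locked sectors, history sectors, the treatment of periodic histories and the hub graph come from the $S$-machine literature; see [O, OS20] and the recent account in [GW]. The word problem of $Q$ is encoded by Mihailova's construction [Mi].

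The main new point is that area needs to be estimated only when the machine does *not* accept, because acceptance collapses the group. We design a machine for which two short estimates then suffice.

- Four adjacent sectors satisfy a linear space bound. A heavy-path summation, as in [ST], turns this into a quadratic bound for the group without the hub.
- The bands leaving a hub diverge so fast that all hubs can be removed by cuts of linear total length.

We write $|p|$ for the length of a word, or the reduced length of an element of a free group, and $\equiv$ for letter-for-letter equality. We use the standard facts that right-angled Artin groups are QD, and that free and direct products of two QD groups are QD.

## 2. Adding long relators

Let $V$ be a group with a given finite presentation. Let $M$ be a multiple HNN extension of $V$, presented by adding finitely many stable letters $q$ and finitely many (possibly zero) relations $qsq^{-1}=s'$, where $s,s'$ are generators of $V$.

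Let $G$ be obtained from $M$ by adding finitely many *hub relators*. Assume that each contains at least 66 occurrences of stable letters, all with exponent $+1$. For a word $p$, let $\nu(p)$ be the number of its letters that are not stable letters or their inverses.

We use disc (van Kampen) diagrams and spherical diagrams. A diagram is *reduced* if no two cells are mirror images across a common edge. Every null word bounds a reduced disc diagram, and $\pi_2$ of the presentation complex is generated as a module by reduced spherical diagrams; see [LS, CH].

A *hub* is a cell labelled by a hub relator. The cells $qsq^{-1}=s'$ join along their $q$-edges to form bands. A *spoke* is a maximal band with an end on a hub. Its *length* is its number of cells, which may be zero. Its other end is on a hub or on the boundary. Hubs at the two ends of a spoke have opposite orientations, so they are distinct.

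The hubs and spokes thus form a graph $\Lambda$ in the sphere, without loops. For a disc diagram we include a vertex $\infty$ in the outer region, at which the spokes reaching the boundary end.

A *bigon* is a face of $\Lambda$ that is a disc with two corners. Corners of bigons are *thin*, and all other corners are *thick*. A *fan* is a sequence of consecutive spokes at a hub with thin corners between them. All spokes of a fan end at the same vertex, and the subdiagram between two neighbouring spokes contains no hubs.

**Proposition 2.1.** Suppose that every reduced disc or spherical diagram over $G$ satisfies the following.

- **(H1)** No fan of 7 spokes joins two hubs.
- **(H2)** If a fan of 13 spokes, of lengths $h_0,\dots,h_{12}$, ends on the boundary, then the label $p$ of the boundary arc that it spans satisfies $\nu(p)\ge h_0+h_6+h_{12}$.

Then $V$ embeds in $G$. If $M$ is QD, so is $G$. If the presentation of $M$ is aspherical, so is that of $G$.

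*Proof.* Take a reduced diagram with $h\ge1$ hubs. Let $\Lambda$ have $v\le h+1$ vertices, $e$ edges and $b$ bigons. It has $k=2e-2b$ thick corners. Every disc face other than a bigon has at least three corners, and the remaining faces have non-positive Euler characteristic. Hence
$$2\le v-e+b+k/3=v-k/6,$$
so $k<6h$.

Some hub therefore has at most 5 thick corners. It has at least 61 thin corners, lying in at most 5 runs, so it carries a fan of 13 spokes. By (H1), this fan ends on the boundary.

It follows that a reduced spherical diagram has no hubs, which proves the assertion on asphericity. A reduced disc diagram with no stable letters on its boundary also has no hubs. Since $V$ embeds in $M$, it embeds in $G$.

Now let $\Delta$ be a reduced disc diagram with $h\geq1$ hubs and boundary word $p$ of length $n$. At most $n$ thin corners at hubs belong to bigons with a corner at $\infty$. By (H1), the other thin corners at hubs come in runs of at most 5, each followed by a thick corner. So $66h\le n+6k\le n+36h$, and in particular $h\le n$.

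Let $D$ be the maximal length of a hub relator.

*Claim.* $\Lambda$ has a spanning tree whose spokes have total length at most $\nu(p)+Dh$.

We use induction on $h$, the case $h=0$ being trivial. Choose a hub with a fan of 13 spokes ending on the boundary. Remove the hub, the fan and the twelve subdiagrams between its spokes. This leaves a reduced disc diagram $\Delta'$ with $h-1$ hubs.

In the boundary word $p'$ of $\Delta'$, the arc spanned by the fan is replaced by one side of each outermost spoke and part of the boundary of the hub. By (H2),
$$\nu(p')\le\nu(p)-(h_0+h_6+h_{12})+h_0+h_{12}+D=\nu(p)-h_6+D.$$
A spanning tree for $\Delta'$, together with the middle spoke of the fan, gives a spanning tree for $\Delta$. By induction its total length can be taken at most $h_6+\nu(p')+D(h-1)\le\nu(p)+Dh$. This proves the claim.

Remove from $\Delta$ all hubs and the spokes of this tree. This removes $O(n)$ cells and leaves a disc diagram over $M$ of perimeter $O(n)$. If $M$ is QD, that diagram can be replaced by one of area $O(n^2)$. So $p$ has area $O(n^2)$ in $G$. ∎

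## 3. The machine

Let $Q=\langle Y\mid\mathcal R\rangle$ and $u\in F(Y)$. Let $\mathcal N$ be the normal closure of $\mathcal R$ in $F(Y)$. Regard $X=Y\sqcup\mathcal R$ as an alphabet, and define $\lambda,\rho:F(X)\to F(Y)$ by
$$\lambda(y)=\rho(y)=y\quad(y\in Y),\qquad \lambda(r)=1,\quad\rho(r)=r\quad(r\in\mathcal R).$$
These homomorphisms agree modulo $\mathcal N$. If $u\in\mathcal N$, then writing $u$ as a product of conjugates of relators gives $h\in F(X)$ with $\lambda(h)=1$ and $\rho(h)=u$.

**Rules.** The set $\Theta$ consists of a *guess rule* $\gamma_x$ and a *test rule* $\tau_x$ for each $x\in X$, and one further rule $\zeta$. For $h\in F(X)$, let $\gamma(h)$ and $\tau(h)$ be its copies in guess rules and in test rules.

**Sectors.** There is a sector for each $i\in\mathbb Z/66$. Each has a type and a tape alphabet $A_i$. These alphabets are disjoint, and $A$ is their union.

- If $i\equiv0\pmod3$, the type is W (work), and $A_i$ is a copy of $Y$.
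- If $i\equiv1\pmod3$, the type is C (certificate), and $A_i$ is a copy of $X$.
- If $i\equiv2\pmod3$, the type is R (record), and $A_i$ has two letters $\dot\theta,\ddot\theta$ for each $\theta\in\Theta\setminus\{\zeta\}$.

Guess rules *lock* the W sectors. The rule $\zeta$ locks the W and C sectors. There are no other locks.

**The group $V$.** Its generators are the letters of $A$, letters $\theta_i$ for $\theta\in\Theta$ and $i\in\mathbb Z/66$, and one extra letter $\zeta_*$. Its relations are
$$[\theta_i,a]=1\qquad(a\in A_i,\ \theta\text{ does not lock sector }i).$$
This is a right-angled Artin group on a bipartite graph. So it is QD, and this presentation is aspherical.

Let $\kappa:V\to F(A)$ be the retraction that kills all $\theta_i$ and $\zeta_*$. Let $\pi:V\to F(\Theta)$ kill $A$ and send $\theta_i\mapsto\theta$ and $\zeta_*\mapsto\zeta$.

**Ports.** Sector $i$ has two *ports*, which are homomorphisms $\ell_i,r_i:F(\Theta)\to V$. The table gives the pair $(\ell_i(\theta),r_i(\theta))$. All tape words are written in the alphabet $A_i$.

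| Type | $\theta=\gamma_x$ | $\theta=\tau_x$ | $\theta=\zeta$ |
|---|---|---|---|
| W | $(\theta_i,\ \theta_i)$ | $(\theta_i\lambda(x),\ \theta_i\rho(x))$ | $(\zeta_i,\ u^{-1}\zeta_iu)$ |
| C | $(\theta_i,\ \theta_ix)$ | $(\theta_ix,\ \theta_i)$ | $(\zeta_i,\ \zeta_i)$ |
| R | $(\theta_i\dot\theta,\ \theta_i\ddot\theta)$ | $(\theta_i\dot\theta,\ \theta_i\ddot\theta)$ | $(\zeta_i,\ \zeta_i)$ |

There is **one exception**: we set $r_1(\zeta)=\zeta_*$.

Every port $\alpha$ satisfies $\pi\alpha=\mathrm{id}$, so it is injective.

Add a new generator, with its defining relation, for each $\ell_i(\theta)$ and each $r_i(\theta)$. This does not change the homotopy type of the presentation complex. Let $S$ be the resulting generating set of $V$. For a port $\alpha$ and a reduced word $H$ over $\Theta$, we spell $\alpha(H)$ as a word of length $|H|$ over $S$. Note that $|\pi(s)|\le1$ for all $s\in S$.

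**The groups $M$ and $G$.** Put
$$M=\langle V,\ q_i\ (i\in\mathbb Z/66)\mid q_i\,\ell_i(\theta)\,q_i^{-1}=r_{i-1}(\theta)\ \ (\theta\in\Theta)\rangle,$$
$$G=M/\langle\!\langle q_0q_1\cdots q_{65}\rangle\!\rangle,\qquad w=\zeta_1^{-1}\zeta_* .$$
The group $M$ is a multiple HNN extension of $V$ along free groups, so its presentation is aspherical. Extend $\pi$ to $M$ by $\pi(q_i)=1$. The element $w$ has infinite order in $V$, as one sees in the abelianisation.

**Lemma 3.1.** If $u=1$ in $Q$, then $w=1$ in $G$.

*Proof.* For $H\in F(\Theta)$ put $v_i(H)=\ell_i(H)^{-1}r_i(H)$. Then $q_iv_i(H)=r_{i-1}(H)^{-1}q_ir_i(H)$. Multiplying these equations gives
$$q_0v_0(H)\,q_1v_1(H)\cdots q_{65}v_{65}(H)=1\quad\text{in }G.\tag{1}$$

Choose $h$ with $\lambda(h)^{-1}\rho(h)=u$, and let $H=\gamma(h)\tau(h)$. By the table, $v_i(H)$ equals $u$ in type W, equals $1$ in type C, and lies in $F(A_i)$ in type R.

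Now $v_i(H\zeta)=\ell_i(\zeta)^{-1}v_i(H)r_i(\zeta)$. This equals $v_i(H)$ for every $i\ne1$, whereas $v_1(H)=1$ and $v_1(H\zeta)=w$. Comparing (1) for $H$ and for $H\zeta$ gives $w=1$. ∎

## 4. Computations

**Throughout Sections 4 and 5 we assume that $u\ne1$ in $Q$.** Implied constants may depend on the presentation of $Q$ and on $u$.

The group $V$ is a multiple HNN extension of $F(A)$. The stable letter $\theta_i$ centralises the associated subgroup $F(A_i)$, unless $\theta$ locks sector $i$, in which case the associated subgroup is trivial. It is also trivial for $\zeta_*$. Each port value $\alpha(\theta)$ involves exactly one of these stable letters.

Let $\alpha,\beta$ be ports and $H$ a non-empty reduced word over $\Theta$. A *computation* with ports $(\alpha,\beta)$ and *history* $H$ is given by an element $v\in F(A)$ such that
$$v(P):=\alpha(P)^{-1}\,v\,\beta(P)\in F(A)\quad\text{for every prefix }P\text{ of }H.$$
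The elements $v(P)$ are its *contents*.

By Britton's lemma, $\alpha$ and $\beta$ belong to the same sector, whose type we call the type of the computation. The computation is *reflected* if the two ports are the same, and *straight* otherwise. We say that a rule *occurs* in $H$ if it or its inverse does.

**Lemma 4.1.**

(a) We have $v(P)=\kappa\alpha(P)^{-1}\,v\,\kappa\beta(P)$. In particular, the lengths of consecutive contents differ by $O(1)$.

(b) At a step whose rule locks the sector, the content before and after is $1$. The only exception is the rule $\zeta$ in a straight W computation, where the content is $u^{\pm1}$.

(c) If some content of a straight W computation is $1$, then $\zeta$ does not occur in its history.

*Proof.* For (a), apply $\kappa$.

For (b), apply Britton's lemma with a trivial associated subgroup. For example, $\zeta_i^{\mp1}vu^{-1}\zeta_i^{\pm1}u\in F(A)$ forces $v=u$. Interchanging the two ports gives $v=u^{-1}$. In all other cases the element between the two stable letters is a conjugate of $v$, so $v=1$.

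For (c), the maps $\kappa\ell_i$ and $\kappa r_i$ take values in $F(A_i)=F(Y)$ and agree modulo $\mathcal N$. By (a), if one content is $1$, then all contents lie in $\mathcal N$. Since $u\notin\mathcal N$, part (b) excludes $\zeta$. ∎

Let $T$ be the Cayley tree of $F(\Theta)$. Through $\pi$, a word $g$ over $S$ traces a path of length at most $|g|$ from any chosen vertex of $T$.

**Lemma 4.2.** Suppose that $\alpha(H)=g\,\beta(K)\,g'$ in $V$, where $\alpha,\beta$ are ports and $g,g'$ are words over $S$. Let $H\equiv PJP'$ be reduced, with $J$ non-empty. Suppose that the segment $[P,PJ]\subset T$ shares no edge with the path of $g$ starting at $1$, and none with the path of $g'$ ending at $H$. Then
$$v=\alpha(P)^{-1}\,g\,\beta(\pi(g)^{-1}P)$$
is the initial content of a computation with ports $(\alpha,\beta)$ and history $J$.

*Proof.* Let $\mathcal T$ be the Bass–Serre tree of $V$, with vertex set $V/F(A)$. The map $\pi$ induces a map $\mathcal T\to T$ that takes edges to edges. The words $\alpha(H)$ and $g\beta(K)g'$ trace paths in $\mathcal T$ with the same endpoints.

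The first path projects isomorphically onto $[1,H]$, so it is a geodesic. The second path must therefore traverse all of its edges. By hypothesis, the edges over $[P,PJ]$ can only be traversed while reading $\beta(K)$. Thus, for every vertex $x$ of $[P,PJ]$,
$$\alpha(x)F(A)=g\,\beta(\pi(g)^{-1}x)F(A).$$
This is the assertion. ∎

### A linear space bound

A *chain* consists of four computations $\mathcal C_1,\dots,\mathcal C_4$ with the same history, where $\mathcal C_j$ has ports $(\alpha_{j-1},\beta_j)$, subject to two conditions.

- For each $j=1,2,3$ there is an $i$ with $\{\beta_j,\alpha_j\}=\{r_{i-1},\ell_i\}$.
- Each reflected $\mathcal C_j$ has non-trivial initial content. All its contents are then non-trivial, since they are conjugate.

Consecutive computations lie in adjacent sectors. Suppose that $\mathcal C_2$ or $\mathcal C_3$ lies in sector $i$. If it is straight, its two neighbours lie in sectors $i-1$ and $i+1$, so all three types appear in the chain. If it is reflected with port $\ell_i$, both neighbours lie in sector $i-1$. If it is reflected with port $r_i$, both lie in sector $i+1$.

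**Lemma 4.3.** If the initial and final contents of all four computations in a chain have length at most $m$, where $m\ge1$, then all their contents have length $O(m)$.

*Proof.* We first show that the history has the form
$$H\equiv H_1H_2^{\,k}H_3,\qquad k\ge0,\quad |H_1|,|H_2|,|H_3|\le2m.\tag{2}$$

*Case 1: $\zeta$ occurs in $H$.* By Lemma 4.1(b), every W or C computation in the chain is straight. One of $\mathcal C_2,\mathcal C_3$ has type W or C, so all three types appear. Lemma 4.1(b) and (c), applied to a W computation, show that no guess rule occurs.

In a C computation, the content is $1$ at every occurrence of $\zeta$. A subword $\tau(h)$ of $H$ multiplies the content on one side by $h^{\pm1}$. So there are no test rules between two occurrences of $\zeta$. Moreover, at most $m$ letters precede the first occurrence, and at most $m$ follow the last. This gives (2) with $H_2=\zeta^{\pm1}$.

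*Case 2: $\zeta$ does not occur, and some R computation is straight.* After inverting its contents if necessary, we have $v(H)=\dot H^{-1}v\ddot H$, where $\dot H,\ddot H$ are the two copies of $H$. Deleting all letters except the singly dotted ones gives $|H|\le2m$. So (2) holds with $k=0$.

*Case 3: $\zeta$ does not occur, and no R computation is straight.* We claim that some reflected computation has a port $\alpha$ for which $\hat H=\kappa\alpha(H)$ is a letter-for-letter copy of $H$.

If the chain has an R computation, that one will do. Otherwise $\mathcal C_2$ and $\mathcal C_3$ are both reflected, and their types are W and C in some order. The W computation excludes guess rules, by Lemma 4.1(b). The C computation has neighbours of type W, so its port is $\ell_i$. Since $\kappa\ell_i(\tau_x)=x$, the claim follows.

Thus there is $v\neq1$ with $|v|\le m$ and $|\hat H^{-1}v\hat H|\le m$. In the Cayley tree of $F(A)$, both $1$ and $\hat H$ lie within $m/2$ of the axis of $v$. Apart from initial and final segments of length at most $m/2$, the geodesic $[1,\hat H]$ therefore lies in this axis. The label of the axis is periodic, with period of length at most $m$. This gives (2).

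Now consider any of the four computations, with ports $(\alpha,\beta)$. By Lemma 4.1(a),
$$v(H_1H_2^{\,j})=a^{-j}cb^{\,j},\qquad a=\kappa\alpha(H_2),\quad b=\kappa\beta(H_2),\quad c=v(H_1).$$
The elements $a$, $b$, $c$ and $a^{-k}cb^k$ have length $O(m)$.

Choose a vertex $x$ on the axis of $a$ with $|x|\le|a|$, taking $x=1$ if $a=1$. Choose $y$ similarly for $b$. The distance between two linearly parametrised geodesics in a tree is convex, so $j\mapsto d(a^jx,cb^jy)$ is convex. This function differs from $|a^{-j}cb^j|$ by at most $|a|+|b|$. Hence $|a^{-j}cb^j|=O(m)$ for $0\le j\le k$. Every other content is within $2m$ steps of one of these. ∎

### Divergence

As in Section 2, $\nu(p)$ counts the letters of $p$ other than the $q_i^{\pm1}$.

**Lemma 4.4.** Fix $i$ and $H_0,\dots,H_6\in F(\Theta)$. Let $p_1,\dots,p_6$ be words such that
$$p_j=\ell_{i+j}(H_{j-1})^{-1}\,r_{i+j}(H_j)\quad\text{in }M.$$
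Then $\nu(p_1)+\dots+\nu(p_6)\ge|H_0|+|H_6|$.

*Proof.* Each $p_j$ represents an element of $V$. If it contains a $q$-letter, Britton's lemma gives a subword $q^{\epsilon}gq^{-\epsilon}$, where $g$ is a word over $S$ equal to some $\alpha(K)$. Here $\alpha$ is a port, and the whole subword equals $\beta(K)$ for another port $\beta$. Since $|K|=|\pi(g)|\le|g|$, replacing the subword by $\beta(K)$ does not increase $\nu$.

We may therefore assume that each $p_j$ is a word over $S$. It traces a path in $T$ from $H_{j-1}$ to $H_j$.

Choose $b$ such that sector $i+b$ has type R and, among our six sectors, there is a W sector before it and a W sector after it. Write $H_{b-1}\equiv PE$ and $H_b\equiv P'E'$, where $P$ and $P'$ are the longest prefixes in which $\zeta$ does not occur.

We claim that the path of $p_1\cdots p_{b-1}$, from $H_0$ to $H_{b-1}$, visits $P$. Suppose not. Then $E$ is non-empty and begins with some $\zeta^\epsilon$, and every vertex of the path has $P\zeta^\epsilon$ as a prefix. Take $j<b$ such that sector $i+j$ has type W. Apply Lemma 4.2 to
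$$\ell_{i+j}(H_{j-1})=r_{i+j}(H_j)\,p_j^{-1},$$
with $g$ empty and with the segment $[1,P\zeta^\epsilon]$. We obtain a straight W computation with initial content $1$ and history $P\zeta^\epsilon$, contrary to Lemma 4.1(c).

The same argument, with a W sector after sector $i+b$, shows that the path of $p_{b+1}\cdots p_6$ visits $P'$. Hence
$$\sum_{j<b}|p_j|\ge|H_0|-|P|+|E|,\qquad\sum_{j>b}|p_j|\ge|H_6|-|P'|+|E'|.$$

Finally, retract $V$ onto $F(A_{i+b})$ by killing all its other original generators. Every letter of $S$ has image of length at most 1. The image of $\ell_{i+b}(P)^{-1}r_{i+b}(P')$ has length $|P|+|P'|$, because the two ports copy $P$ and $P'$ into disjoint alphabets. So
$$|p_b|\ge|P|+|P'|-|E|-|E'|.$$
Adding the three inequalities proves the lemma. ∎

## 5. The quadratic bounds

**Proposition 5.1.** $M$ is QD.

*Proof.* Let $p$ be a word of length $n$ with $p=1$ in $M$. It traces a closed path at the base vertex of the Bass–Serre tree of $M$ over $V$.

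**Step 1: excursions.** An *excursion* is a subword $c\equiv q_i^{\epsilon}p_cq_i^{-\epsilon}$ of $p$ whose first letter crosses an edge away from the base vertex, and whose last letter is the next crossing of that edge. Each $q$-letter begins or ends exactly one excursion. Any two excursions are nested or disjoint. The *children* of $c$ are the maximal excursions inside $p_c$.

Put $H_c=\pi(c)$, so that $|H_c|\le|c|$. In $M$ we have
$$p_c=\alpha_c(H_c),\qquad c=\beta_c(H_c),$$
where $(\alpha_c,\beta_c)$ is $(\ell_i,r_{i-1})$ if $\epsilon=1$, and $(r_{i-1},\ell_i)$ if $\epsilon=-1$.

Let $\hat p_c$ be the word over $S$ obtained from $p_c$ by replacing each child $d$ by $\beta_d(H_d)$. Then $|\hat p_c|\le|c|$. Let $\operatorname{Ar}(c)$ be the area in $V$ of the relation $\hat p_c=\alpha_c(H_c)$.

Working from the innermost excursions outwards, convert each $c$ into $\beta_c(H_c)$, at an additional cost of $\operatorname{Ar}(c)+|H_c|$. What remains of $p$ is a null word of $V$ of length at most $n$. Since $\sum_c|H_c|\le n^2$, we obtain
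$$\operatorname{Area}_M(p)\le O(n^2)+\sum_c\operatorname{Ar}(c).\tag{3}$$

For each excursion that has children, choose a longest child and call it *heavy*. Given $c$, put $c_0=c$ and let $c_j$ be the heavy child of $c_{j-1}$. Set $|c_4|=0$ if $c_4$ does not exist, and put $m(c)=|c|-|c_4|$.

**Step 2: we show that $\operatorname{Ar}(c)=O(m(c)\,|c|)$.** Write $m=m(c)$. If $c_4$ does not exist, then $m=|c|$, and the bound holds because $V$ is QD.

Otherwise write $\alpha_j,\beta_j,H_j$ for the data of $c_j$. For $j=1,\dots,4$, singling out the heavy child gives $\hat p_{c_{j-1}}\equiv g_j\beta_j(H_j)g_j'$. Thus
$$\alpha_{j-1}(H_{j-1})=g_j\,\beta_j(H_j)\,g_j'\ \text{ in }V,\qquad\sum_{j=1}^4(|g_j|+|g_j'|)\le m.\tag{4}$$

Let $\Sigma\subset T$ be the subtree traced by $g_1g_2g_3g_4$ starting at $1$. Let $\Sigma'$ be the subtree traced by $g_4'g_3'g_2'g_1'$ ending at $H_0$. Together they have at most $m$ edges. For $0\le j\le4$, the vertex $o_j=\pi(g_1\cdots g_j)$ lies in $\Sigma$, and $o_jH_j$ lies in $\Sigma'$.

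If $\Sigma$ meets $\Sigma'$, then $|H_0|,|H_1|\le m$. So $\operatorname{Ar}(c)=O(m^2)$, which suffices.

Otherwise let $J$ be the label of the shortest path from $\Sigma$ to $\Sigma'$. This path lies in every segment $[o_j,o_jH_j]$. It gives factorisations $H_j\equiv P_jJP_j'$ with $|P_j|,|P_j'|\le m$. Translate $T$ by $o_{j-1}^{-1}$ and apply Lemma 4.2 to (4). We obtain a computation $\mathcal C_j$ with ports $(\alpha_{j-1},\beta_j)$ and history $J$. Its initial and final contents are
$$\alpha_{j-1}(P_{j-1})^{-1}g_j\,\beta_j(P_j)\qquad\text{and}\qquad\alpha_{j-1}(P'_{j-1})\,(g_j')^{-1}\beta_j(P_j')^{-1}.$$
Applying $\kappa$ shows that both have length $O(m)$ in $F(A)$.

Suppose that $\mathcal C_j$ is reflected and has trivial initial content. Then the first letters of $c_{j-1}$ and $c_j$ are mutually inverse, and the element $g_j$ between them lies in the image of $\alpha_{j-1}$. These letters therefore cross the same edge of the Bass–Serre tree, contrary to the definition of $c_{j-1}$.

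Hence $\mathcal C_1,\dots,\mathcal C_4$ is a chain. By Lemma 4.3, all contents of $\mathcal C_1$ have length $O(m)$.

These contents cut the relation (4) for $j=1$ into two relations of length $O(m)$ and $|J|$ relations of the form
$$\alpha_0(\theta)^{-1}v\,\beta_1(\theta)=v',\qquad\theta\in\Theta^{\pm1},\quad |v|,|v'|=O(m).$$
Each relation of the latter form has area $O(m)$: spell out the two port letters, and commute one stable letter of $V$ across a tape word of length $O(m)$. Therefore $\operatorname{Ar}(c)=O(m^2+m|J|)=O(m|c|)$.

**Step 3: summation.** We have $m(c)\,|c|\le|c|^2-|c_4|^2$. Call an excursion a *head* if it is not a heavy child. Every excursion lies in exactly one sequence $e,e_1,e_2,\dots$ of successive heavy children starting at a head $e$. The sum of $|c|^2-|c_4|^2$ along this sequence telescopes to at most $4|e|^2$.

A child that is not heavy has at most half the length of its parent. So a head properly contained in exactly $d$ other heads has length at most $2^{-d}n$. The heads with a given $d$ are disjoint, so their lengths sum to at most $n$. Hence
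$$\sum_c m(c)\,|c|\le4\sum_{d\ge0}2^{-d}n^2=8n^2.$$
With (3) and Step 2, this proves the proposition. ∎

**Proposition 5.2.** $G$ is QD, its presentation is aspherical, and $V$ embeds in $G$. In particular, $G$ contains $\mathbb Z^2$, and $w$ has infinite order in $G$.

*Proof.* We verify the hypotheses of Proposition 2.1. Consider a fan of 7 spokes in a reduced diagram, with letters $q_{i+1},\dots,q_{i+7}$. Reading the rules of their cells away from the hub gives words $H_0,\dots,H_6$ over $\Theta$. These words are reduced, because the diagram is.

Consider the subdiagram between the spokes with letters $q_{i+j}$ and $q_{i+j+1}$. It is bounded by two sides labelled $\ell_{i+j}(H_{j-1})$ and $r_{i+j}(H_j)$, which start at one vertex of the hub, and by a path joining their other ends. Let $p_j$ be the label of that path. The subdiagram has no hubs, so $p_1,\dots,p_6$ satisfy the hypothesis of Lemma 4.4.

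If the fan ends on another hub, every $p_j$ is empty, since the hub relator consists of $q$-letters only. Lemma 4.4 gives $H_0=1$, so the two hubs share an edge. Each $q_i$ occurs just once in the hub relator, so they are mirror images across that edge. This contradiction proves (H1).

For a fan of 13 spokes ending on the boundary, apply Lemma 4.4 to its first seven spokes and to its last seven. This gives $\nu(p)\ge h_0+2h_6+h_{12}$, which proves (H2).

Now apply Propositions 2.1 and 5.1. The letter $\zeta_2$ and any letter of $A_2$ generate a copy of $\mathbb Z^2$ in $V$. ∎

## 6. Proofs of the main results

### Proof of Theorem A

The word $u$ is now arbitrary again. Construct $G$ and $w$ from $Q$ and $u$ as in Section 3. Let $Z=\langle\mathcal Y\mid\mathcal S\rangle$, and put
$$V'=G*B*F(\mathcal Y),\qquad M'=V'*\langle t\rangle.$$
Let $s_1,\dots,s_k$ list the generators of $G$, the generators of $B$, the words of $\mathcal S$, and the empty word. For $0\le j\le k$ put
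$$U_j=w^{66j+1}\,t\,w^{66j+2}\,t\cdots w^{66j+66}\,t.$$
Define $\mathcal P$ by adding to the presentation of $M'$ the relators
$$U_0,\qquad U_js_jt\quad(1\le j\le k).\tag{5}$$
This construction is effective.

*Suppose that $u=1$ in $Q$.* By Lemma 3.1, $w=1$ in $G$. So the relators (5) become $t^{66}$ and $t^{66}s_jt$. Since one $s_j$ is empty, they are equivalent to $t=s_1=\dots=s_k=1$. Hence $\Gamma\cong Z$.

*Suppose that $u\ne1$ in $Q$.* We apply Proposition 2.1 to $V'$ and $M'$, with stable letter $t$ and hub relators (5). All spokes have length zero, so (H2) holds trivially.

Call the word between two cyclically consecutive letters $t$ of a relator a *coefficient*. Apart from at most one coefficient $s_j$ in each relator, the coefficients are the displayed powers of $w$. Each exponent is used in just one position of one relator.

A fan of 7 spokes joining two hubs gives six equalities in $M'$, each between a coefficient of one hub and a coefficient of the other. At least one of them equates two of the displayed powers, say $w^a=w^b$. By Proposition 5.2, $a=b$. The hubs then carry the same relator and share an edge in the same position, so the diagram is not reduced. This proves (H1).

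Thus $V'$ embeds in $\Gamma$, and so do $B$ and $\mathbb Z^2$. By Proposition 5.2, $M'$ is QD if $B$ is QD, and its presentation is aspherical if that of $B$ is. Proposition 2.1 transfers both properties to $\Gamma$ and $\mathcal P$. ∎

For the corollaries, fix a finitely presented group $Q$ with unsolvable word problem (Novikov–Boone). The set of words $u$ with $u\ne1$ in $Q$ is not recursively enumerable. Let $\Gamma_u$ be the group given by Theorem A when $B$ and $Z$ have the empty presentation.

### Proof of Corollary B

Every $\Gamma_u$ is a QD group with a finite aspherical presentation: the empty one if $u=1$, and $\mathcal P$ otherwise. It is trivial exactly when $u=1$ in $Q$. A uniform solution of the word problem, applied to the generators, would decide triviality. ∎

### Proof of Corollary C

If $\bar G$ has finitely many ends, put $K_u=\bar G*\Gamma_u*\Gamma_u$. Otherwise put $K_u=\bar G\times\Gamma_u$. Each $K_u$ is QD, and $K_u\cong\bar G$ if $u=1$.

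If $u\ne1$, then $\Gamma_u$ is infinite. So $K_u$ has infinitely many ends in the first case and one end in the second. In both cases it is not quasi-isometric to $\bar G$, and hence is neither commensurable with nor isomorphic to $\bar G$. ∎

### Proof of Corollary D

Apply Theorem A with $Z=G_+$ and $B=G_-$. The output is always QD, and it has $\mathsf P$ exactly when $u=1$.

For the listed properties take $G_+=1$, and choose $G_-$ as follows.

- For finite, abelian, amenable, free and hyperbolic, take $F_2\times F_2$.
- For torsion-free, take $\mathbb Z/2$.
- For residually finite and linear, take an infinite simple cocompact lattice in a product of two trees [BM].
- For CAT(0) and biautomatic, take the 5-dimensional integral Heisenberg group. It is QD [Al], nilpotent and not virtually abelian. Finitely generated nilpotent subgroups of CAT(0) groups and of biautomatic groups are virtually abelian [BH, Theorem II.7.8], [GS]. ∎

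### Proof of Corollary E

(1) Suppose that a finitely presented group $Z$ is not in $\mathcal C$. Apply Theorem A with this $Z$ and with $B=1$. The output lies in $\mathcal C$ exactly when $u\ne1$. The set of such $u$ would then be recursively enumerable, which is false.

(2) Suppose that a finitely generated group $L$ with solvable word problem contains every $\Gamma_u$. Then $u\ne1$ exactly when there is a non-trivial homomorphism $\Gamma_u\to L$. One can search for such a homomorphism by enumerating tuples of words in the generators of $L$. This gives the same contradiction. ∎
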